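# Isomorphisms of finite order between vector bundles on affine varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the uniqueness part of Griffiths' Oka principle with growth conditions, in every rank and every dimension. On a smooth affine variety, each topological isomorphism between two holomorphic vector bundles of finite order is homotopic to a holomorphic isomorphism of finite order. No stabilization is needed. The main difficulty is to prove Cartan's splitting lemma and Runge's theorem for large matrices with only a polynomial loss in the logarithm of the norm. We obtain them from a quantitative form of the patching method of Horrocks, Quillen and Suslin, and from a resolution by sheaves of noncommutative groups. As an application, we classify the finitely generated projective modules over the ring of functions of finite order.

**Keywords:** Oka principle, finite order, Cartan's lemma, projective modules.
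**AMS classification:** 32L05, 32Q56, 32A15, 13C10.

**Contents**

0. Introduction
1. Vector bundles of finite order on affine varieties
2. Idea of the proof of Theorem 2 in the case of a trivial bundle on a hypersurface
3. The complete proof of Theorem 2 in the general case
4. A classification result for projective modules

## 0. Introduction

By Grauert's theorem [Gra], two holomorphic vector bundles on a Stein manifold are holomorphically isomorphic as soon as they are topologically isomorphic. The theorem gives no bound on the isomorphism. On an affine variety, polynomial growth is impossible in general, because topologically isomorphic algebraic bundles need not be algebraically isomorphic. Griffiths [Gri] proposed that functions of finite order should be enough to recover the topological theory. He and Cornalba [CG] proved this *Oka principle with growth conditions* for line bundles, where the problem is linear. Maican [Ma] reviews the situation in higher rank and studies Finsler metrics of finite order. On the disc, Berndtsson and Rosay [BR] obtained trivializations and a Cartan lemma with bounds. We show that in any rank a bundle of finite order is determined by its topological type, and that the homotopy class of the isomorphism can be prescribed. The proof must control nonlinear gluing for matrices of size $\exp R^C$ on a region of radius $R$. Its central part is in Subsections 3.4 and 3.5, where this gluing is reduced, in a number of operations independent of $R$, to a problem in one variable with parameters.

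Several of the techniques have a long history. The problem in one variable is treated by the method of Horrocks [Ho], Quillen [Qu] and Suslin [Su], together with the canonical bases of control theory [Lu] and Skoda's division theorem [Sk]. Replacing a polyhedron by a graph is Oka's device. Induction on the dimension of a box along a resolution is Cartan's [Ca], and a noncommutative gauge problem is lifted to all the terms of a resolution in Pali's work [Pa]. Our auxiliary loops imitate those of Karoubi and Villamayor [KV]. The last section draws the consequences for projective modules.

## 1. Vector bundles of finite order on affine varieties

We first recall the classical result.

**Theorem 1** (Grauert [Gra]). *On a Stein manifold, every topological complex vector bundle has a holomorphic structure, and every topological isomorphism between holomorphic vector bundles is homotopic to a holomorphic one.*

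Let $X\subset\mathbb C^n$ be a smooth connected closed algebraic subvariety, and put $\langle z\rangle=2+|z|$. A holomorphic function has *finite order* if $|f(z)|\le\exp\langle z\rangle^C$ for some $C$. These functions form a ring $\mathcal O_{\rm fo}(X)$.

**Definition 1.1.** Let $E$ be a holomorphic vector bundle on $X$ with a Hermitian norm on each fibre, not necessarily continuous. We say that $E$ has *finite order* if there is a constant $C$ with the following property. For each $x\in X$, there is a holomorphic frame $e$ on $X\cap B(x,\langle x\rangle^{-C})$ with $\|e^{\pm1}\|\le\exp\langle x\rangle^C$.

A holomorphic isomorphism $f$ between two such bundles has *finite order* if $\|f(z)^{\pm1}\|\le\exp\langle z\rangle^C$ for some $C$.

The definition covers the following bundles.

(a) Bundles with transition matrices of finite order on a finite covering by punctured polycylinders of a compactification, as in [CG]. Shrink the covering and use the given frames to define the norms. By the Łojasiewicz inequality, each of the small balls above lies in one polycylinder.

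(b) Hermitian bundles whose curvature tensor has polynomial growth. After a small ball is rescaled, the curvature is bounded. Hörmander's estimates give bounded sections of $E$ and $E^*$ whose values at the centre are dual bases. Their pairing matrix stays close to the identity on a smaller ball.

(c) Images of idempotent matrices over $\mathcal O_{\rm fo}(X)$, and in particular algebraic bundles. This is Lemma 4.1.

Our main result is the following.

**Theorem 2.** *Let $E$ and $F$ be vector bundles of finite order on a smooth affine variety. Every topological isomorphism $E\to F$ is homotopic to a holomorphic isomorphism of finite order.*

**Corollary 1.** *A topological vector bundle on $X$, of any rank, has at most one structure of finite order, up to isomorphism of finite order.*

**Corollary 2.** *For every $r$, every continuous map from $X$ to $GL_r(\mathbb C)$ or $SL_r(\mathbb C)$ is homotopic to an element of $GL_r(\mathcal O_{\rm fo}(X))$ or $SL_r(\mathcal O_{\rm fo}(X))$, respectively.*

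For Corollary 2, take $E$ and $F$ trivial. In the case of $SL_r$, then divide one column by the determinant. We make no attempt to optimize the order of the isomorphism.

## 2. Idea of the proof of Theorem 2 in the case of a trivial bundle on a hypersurface

This section is only a guide. We work in a cube of size $R$, with matrices of size $\exp R^C$. The usual proofs write a null-homotopic matrix as a product of matrices close to the identity. This uses $\exp R^C$ factors, while we can afford only $R^C$.

On a cube, Cartan's lemma is a problem in one variable with parameters, and algebraic patching solves it with acceptable bounds. So let $X=\{h=0\}$, and let $g(z,s)$ be a homotopy of matrices on $X$ with $g(z,0)=1$. We try to extend $g$ to the cube.

Two local extensions differ by a homotopy $g_1$ which equals $1$ on $\{h=0\}$. The splitting lemma does not preserve this condition, but it does preserve conditions on a parameter. We therefore write
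$$g_1(z,s)=\tilde g_1(z,h(z),s),\qquad \tilde g_1(z,0,s)=1 .$$
Away from $X$ one can take
$$\tilde g_1(z,y,s)=\prod_{j=0}^{m-1}g_1\Big(z,\frac{j}{m}s\Big)^{-1}g_1\Big(z,\frac{j+y/h(z)}{m}s\Big).$$
Near $X$ one moves along the normal direction instead. The number $m$ depends on the domains and not on the size of $g_1$, so it is at most $R^C$.

Two choices of $\tilde g_1$ differ by a matrix which is trivial on $\{y=0\}\cup\{y=h\}$, and we repeat the construction with a second parameter. Each repetition lowers the dimension of the sets on which gluing is needed. The process therefore stops after a bounded number of steps.

## 3. The complete proof of Theorem 2 in the general case

### 3.1. Conventions on bounds, and acyclic sheaves

All objects in this section are families, indexed by a set $I$ which carries a function $\nu:I\to[2,\infty)$. We omit the index, and we require assertions only for large $\nu$. Ranks of bundles and numbers of variables are fixed. The letter $C$ denotes constants independent of the index.

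A quantity is *tame* if it is at most $\nu^C$, and *moderate* if it is at most $\exp\nu^C$. The letter $M$ denotes moderate quantities. For a frame, an isomorphism or a group-valued map, "moderate" applies to the inverse as well.

Every statement is proved for every $I$, and this gives uniformity. A collection of data with common bounds, such as all the points of a box, is a single family over a larger index set. We always treat it in this way.

A *box* in $\mathbb C^a$ is a product of compact intervals in the real coordinates, with tame endpoints. Its dimension is the number of real coordinates which are nonconstant on some member of the family. We write $A^\delta$ for the $\delta$-neighbourhood of $A$ in the maximum norm of the real coordinates. "Near $A$" means on $A^\delta$ for some $\delta=\nu^{-C}$. A moderate map *on* a box is holomorphic and moderate near it, and two maps which agree near it are identified.

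Derivatives of moderate maps are moderate, and so are products of a tame number of moderate factors. The gradient estimate for harmonic functions gives:

$$\text{if } f \text{ and } 1/f \text{ are moderate, then } df/f \text{ is tame.}\tag{3.1}$$

Fix a box $\mathbf Q$. A *sheaf* $\mathcal G$ assigns a set $\mathcal G(Q)$ to every family of boxes $Q\subset\mathbf Q$, with restriction maps. A *cut* of $Q$ is a subdivision by hyperplanes $\{x=\tau_j\}$, where $x$ is one real coordinate and the $\tau_j$ are interior values at mutual distances at least $\nu^{-C}$. It has slices $Q_0,Q_1,\dots$ and walls $\Sigma_j=Q_{j-1}\cap Q_j$. We require two properties of a sheaf:

- A section on $Q$ extends to $Q^\delta\cap\mathbf Q$ for some $\delta=\nu^{-C}$, and two extensions agree after $C$ is increased.
- Sections on the slices of a cut which agree on the walls glue uniquely.

A sheaf of groups is *$k$-acyclic* if, for every cut of a box of dimension at most $k$, every family $c_j\in\mathcal G(\Sigma_j)$ splits as
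$$c_j=a_{j-1}^{-1}a_j,\qquad a_j\in\mathcal G(Q_j).$$
It is *acyclic* if this holds for all $k$. Every sheaf of groups is $0$-acyclic.

A sequence $1\to\mathcal K\to\mathcal G\to\mathcal H\to1$ is *exact* if $\mathcal K$ is the kernel and $\mathcal G\to\mathcal H$ is onto on every family of points. A *$\mathcal K$-torsor* is a sheaf which has a section on every family of points, and on whose nonempty sets of sections $\mathcal K$ acts simply transitively.

**Lemma 3.1.** *(a) If $\mathcal K$ is $k$-acyclic, every $\mathcal K$-torsor has a section on every box of dimension at most $k$.*

*In an exact sequence as above:*

*(b) if $\mathcal K$ is $(k-1)$-acyclic and $\mathcal G$ is $k$-acyclic, then $\mathcal H$ is $k$-acyclic;*

*(c) if $\mathcal K$ and $\mathcal H$ are $k$-acyclic, so is $\mathcal G$.*

*Proof.* (a) By induction on the dimension, there is a section on the family of all the boxes $Q\cap\{x=\tau\}$. It extends to neighbourhoods of a uniform width $\nu^{-C}$, so we have sections on the slices of a fine cut. Split their differences on the walls, correct them, and glue.

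(b) The liftings of $c_j$ to $\mathcal G$ form a $\mathcal K$-torsor on $\Sigma_j$. Lift by (a), split, and project.

(c) Split the image of $c_j$ in $\mathcal H$, and lift the factors to sections $a_j$ by (a). Then split $a_{j-1}c_ja_j^{-1}$ in $\mathcal K$. $\square$

### 3.2. First step: Cartan's lemma on a box

We begin with matrices close to the identity.

**Lemma 3.2.** *Let $A,B\subset\mathbb C$ be closed. Suppose that $A\cap B$ lies in a disc of tame radius and that $A^\eta\cap B^\eta\subset(A\cap B)^{C\eta}$ for $\eta\le\nu^{-C}$. Let $g$ be holomorphic near $A\cap B$, with $\|g-1\|\le\epsilon\le\nu^{-C}$ for a sufficiently large $C$.*

*Then $g=g_Ag_B$, where $g_A$ and $g_B$ are holomorphic near $A$ and $B$ respectively, lie within $\nu^C\epsilon$ of $1$, and tend to $1$ at infinity. They depend holomorphically on parameters.*

*Proof.* Put $\phi=1+\psi(g-1)$, where $\psi$ is a cut-off function with tame gradient, equal to $1$ near $A\cap B$. For a suitable $\eta=\nu^{-C}$, the matrix $\omega=\mathbf 1_{A^\eta}\phi^{-1}\partial_{\bar t}\phi$ vanishes on $B^\eta$. The Neumann series of the Cauchy transform solves $\partial_{\bar t}k=k\omega$ with $\|k-1\|\le\nu^C\epsilon$ and $k(\infty)=1$. Take $g_A=\phi k^{-1}$ and $g_B=k$. $\square$

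**Lemma 3.3.** *Let $V$ be a Hermitian space of tame dimension $D$, with an endomorphism $T$ and vectors $b_1,\dots,b_r$ of moderate norm. Suppose that every unit vector is a combination, with moderate coefficients, of the $T^jb_i$ with $j\le\nu^C$. Then there is $\kappa\in\mathbb N^r$ with $|\kappa|=D$ and*
$$\Big\|\bigwedge_{i}\bigwedge_{j<\kappa_i}T^jb_i\Big\|\ge 1/M .$$

*Proof.* We use induction on $r$. For $r=0$ we have $V=0$.

Let $0<\eta<1$. Orthonormalize $b_1,Tb_1,\dots$ into $u_1,u_2,\dots$. Stop at the first $k$ for which $Tu_k$ is within $\eta$ of $V_1=\operatorname{span}(u_1,\dots,u_k)$. If $\|b_1\|\le\eta$, take $k=0$. Then
$$\|b_1\wedge\dots\wedge T^{k-1}b_1\|\ge\eta^{D^2}.$$

Let $p$ be the orthogonal projection onto $V_1^\perp$, and put $T'=pT|_{V_1^\perp}$. We have $\|pT-T'p\|\le\eta$ and $\|pb_1\|\le\eta$. Hence $\|pT^jb_i-T'^jpb_i\|\le M\eta$ for the exponents concerned.

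If $1/\eta$ exceeds a suitable moderate quantity, successive approximation shows that $T'$ and $pb_2,\dots,pb_r$ satisfy the hypothesis on $V_1^\perp$, with bounds independent of $\eta$. Induction gives $\kappa_2,\dots,\kappa_r$ and a lower bound $1/M_1$ independent of $\eta$. Now fix $\eta$, with $1/\eta$ moderate, so small that the corresponding product of the $pT^jb_i$ has norm at least $1/(2M_1)$. Take $\kappa_1=k$. $\square$

In the next lemma, $\Omega\subset\mathbb C$ is either the unit disc, or a union of rectangles with tame vertices whose sides and mutual distances are at least $\nu^{-C}$. Put $\Gamma=\partial\Omega$. The parameter $x$ ranges near a box $P$.

**Lemma 3.4.** *Let $\Pi(x,t)$ be a moderate idempotent matrix of rank $r$ near $P\times\overline\Omega$. Let $B:\operatorname{Im}\Pi\to\mathbb C^r$ be a moderate morphism with a moderate inverse near $P\times\Gamma$. Suppose that the number $D$ of zeros of $\det B(x,\cdot)$ in $\Omega$ is tame.*

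*(a) There is a moderate frame $a$ of $\operatorname{Im}\Pi$ near $P\times\overline\Omega$ such that $\theta=Ba$ extends holomorphically and invertibly to the exterior of $\Omega$. There it is moderate for tame $|t|$.*

*(b) Suppose that $\Pi=1$ and $B=qg$. Here $q(t)$ is a monic polynomial of tame degree, whose zeros lie in $\Omega$ at distance at least $\nu^{-C}$ from $\Gamma$. Let $\epsilon(x)$ be the supremum of $\|g(x,\cdot)-1\|$ near $\Gamma$. Call $x$ small if $\epsilon(x)\le\nu^{-C}$, for a sufficiently large $C$. We can arrange that, at every small $x$, the matrices $a$ (near $\overline\Omega$) and $\theta/q$ (near the exterior) lie within $\nu^C\epsilon(x)$ of $1$.*

*Proof.* (a) Use $B$ to glue $\operatorname{Im}\Pi$ over $\overline\Omega$ to $\mathbb C^r$ over the exterior. We look for a frame of the resulting bundle $\mathcal E$. The integer $D$ does not depend on $x$. Let $\Delta(x,\cdot)$ be the monic polynomial whose zeros are those of $\det B$ in $\Omega$.

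*Frames on Zariski open sets.* For a vector $F$ holomorphic on $\overline\Omega$, let $\rho_x(F)$ be the sum of the principal parts of $B^{-1}F$ in $\Omega$, viewed in $L^2(\Gamma)$. It is a Cauchy integral over a contour slightly inside $\Gamma$, so it is holomorphic in $x$. The image $V_x$ of $\rho_x$ is isomorphic to the cokernel of $B$ and has dimension $D$. Multiplication by $t$ induces on it the operator $Tv=tv-\frac1{2\pi i}\int_\Gamma v\,dt$, which has tame norm.

If $v\in V_x$ is a unit vector, then $F=B\Pi v$ is holomorphic and $\rho_x(F)=v$. We may replace $F$ by its remainder modulo $\Delta$, namely
$$\frac1{2\pi i}\int_\Gamma\frac{\Delta(\zeta)-\Delta(t)}{(\zeta-t)\Delta(\zeta)}F(\zeta)\,d\zeta .$$
This polynomial has degree less than $D$ and moderate coefficients. So Lemma 3.3 applies. If $e_1,\dots,e_r$ is the standard basis, the holomorphic functions
$$\omega_\kappa(x)=\bigwedge_i\bigwedge_{j<\kappa_i}\rho_x(t^je_i),\qquad|\kappa|=D,$$
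are moderate and satisfy $\max_\kappa\|\omega_\kappa(x)\|\ge1/M$. Their number is tame. Discard those which vanish identically.

Where $\omega_\kappa\ne0$, there is a unique element of $\ker\rho_x$ which differs from $t^{\kappa_i}e_i$ by a combination of the $t^je_l$, $j<\kappa_l$. Let $\theta_\kappa$ be the matrix with these columns. By Cramer's rule its coefficients are at most $M/\|\omega_\kappa\|$.

The determinant of $\theta_\kappa$ is monic of degree $D$, and $a_\kappa=B^{-1}\theta_\kappa$ is holomorphic in $\Omega$. Hence $\det\theta_\kappa=\Delta$, and $a_\kappa$ and $\theta_\kappa$ together form a frame $\vartheta_\kappa$ of $\mathcal E$. For moderate $|t|$, its inverse is at most $M\|\omega_\kappa\|^{1-r}$. Inside $\Omega$ this follows from the maximum principle.

Put $\Theta_\kappa(t',t)=\vartheta_\kappa(t')\vartheta_\kappa(t)^{-1}$. For moderate $|t|$ and $|t'|$,
$$\|\Theta_\kappa(t',t)\|\le M\big(1+|t'-t|\,\|\omega_\kappa\|^{-r}\big).\tag{3.2}$$
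This is clear if $|t'-t|\ge\nu^{-C}$. Otherwise both points lie in one of the two charts. There Cauchy's estimates bound $\Theta_\kappa(t',t)-\Theta_\kappa(t,t)$ by $M|t'-t|\|\omega_\kappa\|^{-r}$.

*Patching.* We use Skoda's theorem [Sk] in the following form. Let $f_1,\dots,f_p$ be holomorphic on a pseudoconvex open subset of $\mathbb C^d$, and put $k=\min(d,p-1)$. Then $\sum f_iu_i=1$ has a holomorphic solution with
$$\int|u|^2|f|^{-4k}\le2\int|f|^{-4k-2},$$
provided the right side is finite.

The bound does not deteriorate with $p$. Apply it to finitely many orthonormal coordinates of $(\omega_\kappa^{\otimes r})_\kappa$, chosen by compactness to carry half of its norm. We obtain holomorphic functions $\chi_\kappa$ with
$$\sum_\kappa\chi_\kappa=1,\qquad|\chi_\kappa|\le M\|\omega_\kappa\|^r .\tag{3.3}$$

Number the indices $\kappa$, and fix a tame $t_*$ at distance at least $1$ from $\Omega$. Put
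$$t_\kappa=t_*+(t-t_*)\sum_{\kappa'\le\kappa}\chi_{\kappa'}(x).$$
By (3.2) and (3.3), the maps $\Theta_\kappa(t_\kappa,t_{\kappa-1})$ and their inverses are moderate. They extend across $\{\omega_\kappa=0\}$ by Riemann's theorem. Their composite maps $\mathcal E_{t_*}=\mathbb C^r$ to $\mathcal E_t$, and it is the required frame.

(b) We may assume that a small $x$ exists. Then $D=r\deg q$. Put $\kappa^0=(\deg q,\dots,\deg q)$.

Let $\mathcal R\subset L^2(\Gamma)$ be the space of the vectors $F/q$ with $\deg F<\deg q$. Let $u(x)$ be the determinant of the map $F/q\mapsto\rho_x(F)$ followed by orthogonal projection onto $\mathcal R$. The coefficients of $F$ are at most $M\|F/q\|$, so $|u|\le M\|\omega_{\kappa^0}\|$.

The vector $\rho_x(F)$ is the Cauchy projection of $g^{-1}F/q$. This projection fixes $\mathcal R$. It has tame norm on $L^2(\Gamma)$, because $\Gamma$ is a circle or a tame number of segments. Hence $|u-1|\le\nu^C\epsilon(x)$ at small $x$.

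At such $x$, Lemma 3.2 gives $g=g_-g_+^{-1}$, with $g_+$ holomorphic inside, $g_-$ holomorphic outside, and both within $\nu^C\epsilon(x)$ of $1$. The matrix $qg_-=Bg_+$ is a monic polynomial of degree $\deg q$. Therefore $\theta_{\kappa^0}=qg_-$ and $a_{\kappa^0}=g_+$.

Replace each $\chi_\kappa$ by $(1-u^r)^m\chi_\kappa$, and then add $1-(1-u^r)^m$ to $\chi_{\kappa^0}$. For tame $m$ this preserves (3.3). At small $x$ we now have
$$|\chi_\kappa|\le2^{-m}M\epsilon(x)\|\omega_\kappa\|^r\qquad(\kappa\ne\kappa^0),$$
with $M$ independent of $m$. Place $\kappa^0$ last and take $m$ large. All the earlier points $t_\kappa$ are then within $\epsilon(x)$ of $t_*$, and the composite of the earlier maps is within $\epsilon(x)$ of $1$. Multiplying the frame by the constant $q(t_*)$ gives (b). $\square$

From now on $G$ is $GL_r$ or $SL_r$.

**Proposition 3.5.** *Consider a cut of a box $U\times P\subset\mathbb C_t\times\mathbb C^d_x$ in a real coordinate of $t$. Let $c_j(t,x,s)$ be moderate maps $\Sigma_j\times[0,1]\to G$, equal to $1$ at $s=0$. Then*
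$$c_j(\cdot,\cdot,1)=a_{j-1}^{-1}a_j$$
*with moderate maps $a_j:Q_j\to G$.*

*Let $\epsilon(x)$ be the supremum of $\|c_j^{\pm1}-1\|$ over $j$ and over the neighbourhoods in $t$ and $s$. Wherever $\epsilon(x)\le\nu^{-C}$, for a sufficiently large $C$, we have $\|a_j(\cdot,x)-1\|\le\nu^C\epsilon(x)$.*

*Proof.* We may suppose that the walls are $\{\operatorname{Re}t=\tau_j,\ |\operatorname{Im}t|\le\ell\}$. Let the data be defined on $\delta$-neighbourhoods, with $4\delta$ less than the spacing of the walls. If the number of walls is odd, add one beyond $U$, with $c_j=1$. Put
$$\Omega=\bigcup_{j\text{ odd}}\{\tau_j<\operatorname{Re}t<\tau_{j+1},\ |\operatorname{Im}t|<\ell+\delta\}.$$
Let $A$ be the union of the even slices of $U$. Put $c=c_j$ for odd $j$ and $c=c_j^{-1}$ for even $j$.

*Passage to a closed contour.* Let $m$ be a large tame integer, and put $\eta=\delta^2/(100m)$. On the rectangle $S_j=\{|\operatorname{Re}t-\tau_j|\le\eta,\ |\operatorname{Im}t|\le\ell+\delta/2\}$ consider
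$$\chi(t)=\Big(1+\Big(\frac{t-\tau_j}{i(\ell+\delta/4)}\Big)^{2m}\Big)^{-1}.$$
Its values lie within $\delta/2$ of $[0,1]$. It is within $e^{-m/\nu^C}$ of $1$ for $|\operatorname{Im}t|\le\ell+\delta/8$. It is within $e^{-m/\nu^C}$ of $0$ in the end zones $|\operatorname{Im}t|\ge\ell+3\delta/8$.

Put $\tilde c=c(t,x,\chi(t))$ on the $S_j$, and $\tilde c=1$ elsewhere. Call an error negligible if it is at most $\epsilon(x)(m\nu)^Ce^{-m/\nu^C}$, with $C$ independent of $m$. Then $\tilde c-1$ is negligible in the end zones.

On $\Gamma^{\eta/2}$, the Cauchy integral of $\tilde c-1$ over the vertical sides of the $S_j$ differs negligibly from $\tilde c-1$. To see this at a point $t$, close the contours by horizontal segments in the end zones, at distance at least $\eta$ from $t$.

Divide the vertical sides into pieces of length about $\eta/10$, and expand the Cauchy kernel to order $m$ at their midpoints. We obtain a matrix $f$, rational in $t$ with fixed poles and holomorphic in $x$, which differs negligibly from $\tilde c$ on $\Gamma^{\eta/2}$.

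*Factorization.* For large $m$, the matrix $f$ has a moderate inverse near $\Gamma$, and Lemma 3.2 applies to $c(\cdot,\cdot,1)f^{-1}$ with the sets $A$ and $\overline\Omega$. It gives $c(\cdot,\cdot,1)=k_Ak_\Omega f$.

Let $q$ be the monic polynomial which clears the poles of $f$ in $\Omega$, and put $B=qk_\Omega f$. The number of zeros of $\det B$ is tame, by (3.1) and the argument principle. Lemma 3.4 gives
$$c(\cdot,\cdot,1)=(k_A\theta/q)\,a^{-1}.$$
Take $a_j=(k_A\theta/q)^{-1}$ for even $j$ and $a_j=a^{-1}$ for odd $j$. The estimate follows from Lemmas 3.2 and 3.4(b).

If $G=SL_r$, the functions $\det a_j$ glue, and we divide the first row of each $a_j$ by the resulting function. $\square$

### 3.3. Second step: approximation on a box

**Lemma 3.6.** *Let $\mathbb B$ be a product of balls whose radii and inverse radii are tame. Let $d$ be a moderate holomorphic function on $\mathbb B$, with $|d|\ge1/M$ at the centre. Consider a random loop in $\frac9{10}\mathbb B$ with tame Lipschitz constant, each of whose points has a tame probability density. Then $|d|\ge1/M$ near some realization of the loop.*

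*Proof.* By the sub-mean inequality, $\log|d|$ has tame $L^1$ norm. So the zero set has tame area in $\frac{19}{20}\mathbb B$. By Lelong's lower bound for the area, its $3\eta$-neighbourhood meets $\frac9{10}\mathbb B$ in a volume at most $\nu^C\eta^2$.

Sample the loop at $\nu^C/\eta$ points. The probability that it comes within $2\eta$ of the zero set is at most $\nu^C\eta$, which is less than $1$ for some $\eta=\nu^{-C}$. Near a loop which stays away, $\log|d|$ equals its mean on balls of radius $\eta$, and is therefore at least $-\nu^C$. $\square$

**Proposition 3.7.** *Let $g(x,t)$ be a moderate map to $SL_r$ near $P\times\{|t|\le2\}$, and let $\Lambda\ge 2$ and $1/\varepsilon$ be moderate. There is a moderate map $\tilde g$ to $SL_r$, defined for $x$ near $P$ and $|t|\le\Lambda$, such that*
$$\tilde g(x,0)=g(x,0),\qquad\|g^{-1}\tilde g-1\|\le\varepsilon\ \text{ near }P\times\{|t|\le3/2\}.$$

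*Proof.* We first work near one point $x_0$, and we may suppose that $g(x_0,0)=1$. Let $g$ be defined for $|x-x_0|<\delta$, and let $d$ be the product of its leading principal minors. Let $m$ be a large tame integer. Apply Lemma 3.6 to the loop
$$\zeta\mapsto(x_0+v\zeta^m,\ t_0\zeta),\qquad|\zeta|=1,$$
where $v$ is uniform in $\{|v|<\delta/2\}$ and $t_0$ is uniform in $\{1.7<|t_0|<1.8\}$. For the values it provides, put
$$g_1(x,t)=g\big(x+v(t/t_0)^m,\ t\big).$$
This map is moderate near $\{x_0\}\times\{|t|\le|t_0|\}$. It differs from $g$ by at most $M(16/17)^m$ for $|t|\le1.6$, with $M$ independent of $m$.

Near the circle $|t|=|t_0|$, Gaussian elimination writes $g_1$ as a product of boundedly many elementary matrices with moderate entries. Truncate the Laurent series of these entries at a large tame order. We obtain a Laurent polynomial $g_2$ in $t$, with values in $SL_r$, which approximates $g_1$ near the circle to any prescribed accuracy $1/M$.

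By Lemma 3.2, $g_1^{-1}g_2=k_+k_-^{-1}$, with $k_+$ holomorphic inside and $k_-$ holomorphic outside. Liouville's theorem gives $\det k_\pm=1$. Thus
$$\tilde g=g_1k_+=g_2k_-$$
is entire in $t$, is bounded by $M(1+|t|)^{\nu^C}$, and approximates $g$. Multiplication by $\tilde g(x,0)^{-1}g(x,0)$ restores the value at $t=0$.

To glue, we may suppose that $\varepsilon\le e^{-\nu}$. Let $\mathcal K$ be the sheaf on $P$ of moderate maps $k(x,t)$ to $SL_r$ with the following properties: $t/\Lambda$ ranges near the square $[-1,1]+i[-1,1]$, we have $k(x,0)=1$, and $\|k-1\|\le\nu^C\varepsilon^2$ near $\{|t|\le3/2\}$.

Apply Proposition 3.5 to the homotopies $k(x,st)$, with $t/\Lambda$ among the parameters. It shows that $\mathcal K$ is acyclic. The approximations with accuracy $\nu^C\varepsilon^2$ form a $\mathcal K$-torsor, and Lemma 3.1(a) finishes the proof. $\square$

**Corollary 3.8.** *Let $g:P\to SL_r$ be moderate, and let $0<\lambda<1$ with $1/\lambda$ moderate. There is a moderate map $\gamma(x,u)$ to $SL_r$, defined for $|u|\le1$, with $\gamma(x,0)=1$ and $\gamma(x,\lambda)=g(x)$.*

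*Proof.* Fix $x_0\in P$ and a large tame $m$. The maps
$$g_j(x,t)=g\Big(x_0+\tfrac jm(x-x_0)\Big)^{-1}g\Big(x_0+\tfrac{j+t}m(x-x_0)\Big),\qquad 0\le j<m,$$
are defined for $|t|\le2$, and $g=g(x_0)\prod_jg_j(\cdot,1)$. Approximate them by Proposition 3.7, with $\Lambda=2/\lambda$. Then $g_j(\cdot,1)=\tilde g_j(\cdot,1)k_j$, with $k_j$ close to $1$.

The matrices $k_j$ and $g(x_0)$ are products of boundedly many elementary matrices with moderate entries. Multiply these entries by $t$, replace $\tilde g_j(\cdot,1)$ by $\tilde g_j(\cdot,t)$, and put $t=u/\lambda$. $\square$

### 3.4. Third step: the resolution and the extension of homotopies

A *polyhedron* is a pair $K=(W,\mathbf Q)$, where $W=\{w=h(z)\}\subset\mathbb C^a\times\mathbb C^b$ is the graph of a fixed polynomial map and $\mathbf Q$ is a box. An object *on $K$* is defined on $W\cap\mathbf Q^\delta$ for some $\delta=\nu^{-C}$.

We allow finitely many further parameters $p$, of two kinds. A parameter of the first kind ranges near a rectangle. A parameter *of gauge $\mu$*, where $\mu\ge2$ is moderate, ranges in a disc of radius $\mu^{-C}$ about $0$, with $C$ depending on the section. Let $S$ be any set of values of $p$.

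Let $\mathcal A_G(Q)$ be the group of moderate maps $g(z,p,s)$ to $G$, defined on $(W,Q)$ and for $s$ near $[0,1]$, such that
$$g=1\quad\text{if } s=0\text{ or }p\in S .$$

If $b=0$, this sheaf is acyclic. Indeed, rescale the discs and apply Proposition 3.5 to the homotopies $\sigma\mapsto c_j(z,p,\sigma s)$, with $p$ and $s$ among the parameters. The estimate, used where $\epsilon=0$, preserves the conditions above.

**Proposition 3.9.** *For every polyhedron, and for all parameters and all $S$, the sheaf $\mathcal A_G$ is acyclic. Each of its sections on $\mathbf Q$ extends from $W$ to a moderate map on the whole box $\mathbf Q$, still equal to $1$ if $s=0$ or $p\in S$.*

*Proof.* Put $H=\epsilon_0(w-h(z))$, where $\epsilon_0=\nu^{-C}$ is so small that $|H|\le1/\nu$ near $\mathbf Q$. Introduce parameters $y_1,y_2,\dots\in\mathbb C^b$ of gauge $2$.

For $k\ge0$, let $\mathcal G_k$ be the sheaf of moderate maps $g(z,w,y_1,\dots,y_k,p,s)$ which equal $1$ if $s=0$, if $p\in S$, or if some $y_i$ is zero. It is acyclic by the case $b=0$. Define $\mathcal N_k$ in the same way, using maps defined only on
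$$W_k=\{y_1+\dots+y_k=H(z,w)\}.$$
Thus $\mathcal N_0=\mathcal A_G$. Eliminating $y_{k+1}$ identifies $\mathcal N_{k+1}$ with the kernel of the restriction $\mathcal G_k\to\mathcal N_k$. The domains correspond because $|H|\le1/\nu$. We claim that
$$1\to\mathcal N_{k+1}\to\mathcal G_k\to\mathcal N_k\to1\tag{3.4}$$
is exact.

Granting this, Lemma 3.1(b) shows by induction on $j$ that all the $\mathcal N_k$ are $j$-acyclic. Lemma 3.1(a) then shows that $\mathcal G_0(\mathbf Q)\to\mathcal N_0(\mathbf Q)$ is onto. This is the proposition.

To prove the claim, let $g$ be a section of $\mathcal N_k$ defined within distance $\delta$ of $(z_0,w_0)$. We omit $p$. Let $y^{(i)}$ be obtained from $y=(y_1,\dots,y_k)$ by replacing $y_i$ with $H-\sum_{l\ne i}y_l$. Then $(z,w,y^{(i)})\in W_k$. Products below run over $0\le j<m$ and $1\le i\le k$, in lexicographic order, and $m$ is a large tame integer.

*First case: $|w_0-h(z_0)|\ge\delta/4$.* Near the point, some coordinate function $\ell$ on $\mathbb C^b$ satisfies $|\ell(H)|\ge\nu^{-C}$. If $k=0$, the set $W_0$ is absent and we take $\tilde g=1$. Otherwise put
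$$\sigma_{j,i}=\frac1m\Big(j+\frac{\ell(y_1+\dots+y_i)}{\ell(H)}\Big),$$
$$\tilde g=\prod_{j,i}g(z,w,y^{(i)},\sigma_{j,i-1}s)^{-1}\,g(z,w,y^{(i)},\sigma_{j,i}s).$$
For large $m$ all the arguments lie in the domain of $g$. On $W_k$ we have $y^{(i)}=y$ and $\sigma_{j,k}=\sigma_{j+1,0}$, so the product telescopes to $g$.

*Second case: $|w_0-h(z_0)|<\delta/4$.* Use $(z,y)$ as coordinates on $W_k$. Then $g$ becomes a map $\hat g(z,y,s)$, defined for $z$ near $z_0$, for $|y|<2^{-C}$ and for $|\sum y_i|<\epsilon_0\delta/2$. Near $(z_0,w_0)$ we have $|H|<\epsilon_0\delta/3$. If $k=0$, take $\tilde g=\hat g$. Otherwise put
$$Y_{j,i}=\tfrac jm\,y^{(i)}+\tfrac1m(y_1,\dots,y_{i-1},0,\dots,0),$$
$$Y'_{j,i}=\tfrac jm\,y^{(i)}+\tfrac1m(y_1,\dots,y_i,0,\dots,0),$$
$$\tilde g=\prod_{j,i}\hat g(z,Y_{j,i},s)^{-1}\,\hat g(z,Y'_{j,i},s).$$
The components of each argument have sum $jH/m+O(1/m)$, so the product is defined for large $m$. On $W_k$ it telescopes to $\hat g(z,0,s)^{-1}\hat g(z,y,s)=g$.

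In both cases $\tilde g$ is moderate, and it equals $1$ if $s=0$ or $p\in S$. Suppose that $y_l=0$. In a factor with $i=l$, the two arguments coincide. In a factor with $i\ne l$, both arguments have $l$-th component zero. So $\tilde g=1$. Hence $\tilde g$ is a section of $\mathcal G_k$, and (3.4) is exact. $\square$

### 3.5. Fourth step: automorphisms of a nontrivial bundle

A normed holomorphic bundle $E$ of rank $r$ on a polyhedron is *moderate* if it has moderate frames on the family of all points of $\mathbf Q$. Define $\mathcal A_E$ like $\mathcal A_G$, with values in $SL(E)$. Define $\mathcal A_{GL(E)}$ in the same way, with values in $GL(E)$. Taking the $r$-th root of the determinant which equals $1$ at $s=0$ gives
$$\mathcal A_{GL(E)}=\mathcal A_{GL_1}\times\mathcal A_E .\tag{3.5}$$

**Lemma 3.10.** *There are boundedly many moderate morphisms $\alpha_l:\mathcal O^r\to E$ and $\beta_l:E\to\mathcal O^r$, and moderate functions $d_l$ and $b_l$, such that*
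$$\alpha_l\beta_l=d_l,\qquad\beta_l\alpha_l=d_l,\qquad\sum_lb_ld_l^2=1 .$$

*Proof.* We first construct moderate morphisms $\alpha:\mathcal O^N\to E$ and $\beta:E\to\mathcal O^N$ with $\alpha\beta=1$, on every box $Q$, with $N=2^{\dim Q}r$. On points we use the frames.

By induction on the dimension, there are such pairs $(\alpha_j,\beta_j)$ on the slices of a fine cut, with $N/2$ in place of $N$. Place the even pairs in the first half of $\mathcal O^N$ and the odd pairs in the second half. On $\Sigma_j$ put
$$c_j=(1+s\beta_{j-1}\alpha_j)(1-s\beta_j\alpha_{j-1})(1+s\beta_{j-1}\alpha_j).$$
This is a section of $\mathcal A_{SL_N}$. At $s=1$ it satisfies $c_j\beta_j=\beta_{j-1}$ and $\alpha_{j-1}c_j=\alpha_j$. Split $c_j=a_{j-1}^{-1}a_j$ by Proposition 3.9. At $s=1$, the pairs $(\alpha_ja_j^{-1},a_j\beta_j)$ glue.

Now let $l$ run over the subsets of $\{1,\dots,N\}$ with $r$ elements. Let $\alpha_l$ and $\beta'_l$ be the corresponding components of $\alpha$ and $\beta$. Put
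$$d_l=\det(\beta'_l\alpha_l),\qquad\beta_l=\operatorname{adj}(\beta'_l\alpha_l)\beta'_l .$$
The Cauchy–Binet formula gives $\sum d_l=1$. A high power of this identity provides the $b_l$. $\square$

Fix a moderate $\mu\ge2$ which bounds the $|d_l|$, the $|b_l|$ and the partial sums $\sigma_l=\sum_{l'\le l}b_{l'}d_{l'}^2$. Let $\mathcal P$ be the sheaf obtained from $\mathcal A_E$ by adding a parameter $u$ of gauge $\mu$ and requiring $g=1$ at $u=0$.

Let $\widehat{\mathcal P}$ be the same sheaf for the trivial bundle, with one more parameter $v$. Here $v/\mu$ ranges near the square $[-1,1]+i[-1,1]$, and we also require $g=1$ at $v=0$. This sheaf is acyclic by Proposition 3.9. The identities of Lemma 3.10 show that
$$J_l:\widehat{\mathcal P}\to\mathcal P,\qquad1+v\,\mathsf m(v)\longmapsto1+\alpha_l\,\mathsf m(d_l)\,\beta_l,$$
is a homomorphism. The determinant of the image is $\det(1+d_l\mathsf m(d_l))=1$.

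**Lemma 3.11.** *Every section of $\mathcal P$ is a product $\prod_lJ_l(\hat c_l)$, and $\mathcal P$ is acyclic.*

*Proof.* Say that a section has *type $l$* if it is the value at $v=d_l^2$ of a moderate family $1+v\,\mathsf n(v)$ of sections of $\mathcal P$, holomorphic for $|v|\le4\mu^2$. This property is stable under conjugation. Such a section is the image under $J_l$ of
$$1+v\,\beta_l\,\mathsf n(d_lv)\,\alpha_l ,$$
whose determinant is $\det(1+d_lv\,\mathsf n(d_lv))=1$.

Every section $c(u)$ is the product of the sections $c_l=c(\sigma_{l-1}u)^{-1}c(\sigma_lu)$. Each $c_l$ has type $l$, by the family
$$c(\sigma_{l-1}u)^{-1}\,c\big((\sigma_{l-1}+b_lv)u\big).$$
These expressions are defined because $u$ has gauge $\mu$. This proves the first assertion.

Let $c=c_1\cdots c_L$ be given on the walls of a cut, with $c_l$ of type $l$. Since $\widehat{\mathcal P}$ is acyclic, the last factor splits as $a_-^{-1}a_+$, where the signs denote the two adjacent slices. Then
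$$a_-ca_+^{-1}=\prod_{l<L}a_-c_la_-^{-1}$$
has the same form with one factor fewer. We conclude by induction on the bounded number $L$. $\square$

Put $\lambda=\mu^{-\nu}$. For large $\nu$ we can evaluate any section of $\mathcal P$ at $u=\lambda$.

**Proposition 3.12.** *The sheaves $\mathcal A_E$ and $\mathcal A_{GL(E)}$ are acyclic, for all parameters and all $S$.*

*Proof.* By (3.5) it is enough to treat $\mathcal A_E$. We prove $k$-acyclicity by induction on $k$, for all bundles, parameters and sets $S$ at once.

Let $\mathcal L$ be the kernel of the evaluation $\mathcal P\to\mathcal A_E$ at $u=\lambda$. Let $\mathcal Z$ be the image sheaf: a section lies in $\mathcal Z(Q)$ if it lifts to $\mathcal P$ on the family of all points of $Q$. It is a normal subsheaf of $\mathcal A_E$.

The sheaf $\mathcal L$ is again of the form $\mathcal A_E$, with one more parameter and a larger $S$. So it is $(k-1)$-acyclic. By Lemmas 3.11 and 3.1(b), $\mathcal Z$ is $k$-acyclic. Let $\mathcal Z'\subset\mathcal A'$ be the corresponding sheaves for the trivial bundle. Then $\mathcal Z'$ is $k$-acyclic too, and $\mathcal A'$ is acyclic by Proposition 3.9.

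Near a point, a moderate frame $e$ identifies $\mathcal A_E$ with $\mathcal A'$ and $\mathcal Z$ with $\mathcal Z'$. We claim that the class of $e^{-1}ge$ modulo $\mathcal Z'$ does not depend on $e$.

Indeed, near the point, $W$ is either absent or a graph over a small box. Two frames differ by a scalar times a moderate map $\gamma_1$ to $SL_r$. Corollary 3.8 gives $\gamma(u)$ with $\gamma(0)=1$ and $\gamma(\lambda)=\gamma_1$. For $g'\in\mathcal A'$, the commutator $\gamma(u)g'\gamma(u)^{-1}g'^{-1}$ shows that $\gamma_1g'\gamma_1^{-1}g'^{-1}\in\mathcal Z'$. This proves the claim.

We can therefore define the sheaf of groups $\mathcal F$ of pairs $(g,g')\in\mathcal A_E\times\mathcal A'$ such that $e^{-1}ge\equiv g'$ modulo $\mathcal Z'$ on the family of all points. There are exact sequences
$$1\to\mathcal Z\to\mathcal F\to\mathcal A'\to1,\qquad1\to\mathcal Z'\to\mathcal F\to\mathcal A_E\to1 .$$
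By Lemma 3.1(c), the first shows that $\mathcal F$ is $k$-acyclic. By Lemma 3.1(b), the second then shows that $\mathcal A_E$ is $k$-acyclic. $\square$

Choose a polynomial map $h$ with $X=\{h=0\}$. Let $Q_R\subset\mathbb C^n$ be the cube centred at $0$ with half-side $R$, and let $X_R$ be the polyhedron $(W,Q_R\times\{0\})$.

**Proposition 3.13.** *Let $1\le R\le R'$ be tame, let $E$ be moderate on $X_{R'}$, and let $1/\varepsilon$ be moderate. Let $g$ be a section of $\mathcal A_E$ on $X_R$, without further parameters. There is a section $\tilde g$ on $X_{R'}$ with $\|g^{-1}\tilde g-1\|\le\varepsilon$ on $X_{R/2}$.*

*Proof.* Near a point, apply Corollary 3.8 to $g(z,s)$, written in a frame. The map $\gamma(z,0,u)^{-1}\gamma(z,s,u)$ lifts $g$ to $\mathcal P$. The kernel $\mathcal L$ is acyclic, so $g$ lifts to $\mathcal P$ on all of $X_R$. By Lemma 3.11 and evaluation at $u=\lambda$,
$$g=\prod_lJ_l(\hat g_l),$$
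where the $\hat g_l(z,v,s)$ take values in $SL_r$ and equal $1$ if $v=0$ or $s=0$.

Extend each $\hat g_l$ to the box $Q_R\times\{0\}$ by Proposition 3.9. Apply Proposition 3.7 successively in the variables $t=2z_i/R$, for $1\le i\le n$. This gives moderate maps $k_l$ on $Q_{R'}\times\{0\}$ which approximate $\hat g_l$ over $Q_{R/2}$ to any prescribed accuracy $1/M$.

Replace $k_l(v,s)$ by $k_l(v,s)k_l(0,s)^{-1}$, and then the new map by $k_l(v,s)k_l(v,0)^{-1}$. This restores the conditions at $v=0$ and $s=0$ and keeps the approximation. Take $\tilde g=\prod_lJ_l(k_l)$. $\square$

### 3.6. Fifth step: elimination of real variables

Two moderate isomorphisms $f,f':E\to F$ on a polyhedron are *homotopic* if $f^{-1}f'$ is the value at $s=1$ of a section of $\mathcal A_{GL(E)}$. This is an equivalence relation.

**Lemma 3.14.** *Let $V$ be a moderate bundle on a polyhedron, and let $\xi$ be one of the coordinates $z_i$. With the other $z_i$ held fixed, there are moderate isomorphisms $\Theta(\xi',\xi):V_\xi\to V_{\xi'}$, holomorphic in all variables for $|\xi'-\xi|\le\nu^{-C}$, with $\Theta(\xi,\xi)=1$.*

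*Consequently, a moderate bundle on $K\times[0,1]$ is moderately isomorphic to the pull-back of its restriction to $s=0$, by an isomorphism which is the identity there.*

*Proof.* Near a point, take $\Theta=e(\xi')e(\xi)^{-1}$. Two solutions differ by an automorphism $k(\eta)$, where $\eta=\xi'-\xi$, with $k(0)=1$. The sheaf of these automorphisms is acyclic: apply Proposition 3.12 to $k(s\eta)$ with $S=\{\eta=0\}$, and put $s=1$. Lemma 3.1(a) now gives $\Theta$.

For the last assertion, compose the maps $\Theta((j+1)s/m,\,js/m)$ for $0\le j<m$, with $m$ large and tame. $\square$

Let $K$ be a polyhedron, let $t$ be a coordinate $z_j$ or $-iz_j$, and put $x=\operatorname{Re}t$. We form a new polyhedron $K^+$ by adding a free coordinate $\xi$ and a dependent coordinate $t-\xi$. The coordinate $\xi$ ranges in the real interval of values of $x$, and $t-\xi$ ranges in the interval of values of $i\operatorname{Im}t$. Thus objects on $K^+$ are defined for $z$ near $K$ and $|\xi-x|\le\nu^{-C}$.

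**Proposition 3.15.** *Let $E$ and $F$ be moderate on $K$. Pull-back gives a bijection between the homotopy classes of moderate isomorphisms $E\to F$ on $K$ and on $K^+$.*

*Proof.* Let $f(\xi)$ be an isomorphism on $K^+$; we omit the variable $z$. Take a fine cut in the direction $x$, and a value $\xi_j$ of $x$ in each slice. Proposition 3.12, applied on $K$, gives
$$f(\xi_{j-1})^{-1}f\big(\xi_{j-1}+s(\xi_j-\xi_{j-1})\big)=a_{j-1}(s)^{-1}a_j(s).\tag{3.6}$$
The maps $f(\xi_j)a_j(1)^{-1}$ glue to an isomorphism $\tilde f$ on $K$.

Suppose that $f$ depends on a parameter $p\in[0,1]$ and is independent of $\xi$ for $p=0,1$. We can then take $S=\{0,1\}$, and $\tilde f=f$ for these two values. This proves injectivity.

For surjectivity we show that $\tilde f$ is homotopic to $f$. On the slices of $K^+$, the maps
$$F_j(\xi,s)=f\big(\xi+s(\xi_j-\xi)\big)\,a_j(s)^{-1}$$
join $f$ to $\tilde f$. On the walls, $c_j=F_{j-1}^{-1}F_j$ equals $1$ for $s=0,1$. By (3.6) it also equals $1$ for $\xi=\xi_{j-1}$. Hence
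$$\sigma\mapsto c_j\big(\xi_{j-1}+\sigma(\xi-\xi_{j-1}),\,s\big)$$
is a homotopy from $1$ to $c_j$ which is trivial for $s=0,1$. Split it by Proposition 3.12, with $s$ as a parameter. This corrects the $F_j$ to a global homotopy with the same ends. $\square$

### 3.7. Sixth step: end of the proof of Theorem 2

**Geometric preparation.** We use standard facts on semialgebraic sets and Nash functions [BCR, Chapters 2, 8 and 9].

An algebraic complement of $TX$ in $X\times\mathbb C^n$ defines a holomorphic semialgebraic retraction $\pi$ of a neighbourhood of $X$ onto $X$. By the Łojasiewicz inequality, $\pi$ is defined and has polynomially bounded derivative where $|h(z)|\le\langle z\rangle^{-C}$. So bundles of finite order, pulled back by $\pi$, are moderate on $X_R$ for tame $R$. A moderate object can be restricted to $X$ and pulled back again, so only its values on $X$ will matter.

Apply the construction $K\mapsto K^+$ to $X_R$ in all $2n$ real coordinates. The resulting polyhedron $Z_R$ consists of the pairs $(z,\xi)$, where $z\in X\cap Q_R$ and $\xi\in\mathbb R^{2n}$ is the list of the real coordinates of $z$.

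By semialgebraic triviality at infinity, there is a semialgebraic homotopy $\Psi_s:X\to X$ with $\Psi_0=\mathrm{id}$ and $\Psi_1(X)$ bounded. Extend it to a continuous semialgebraic map $\mathbb R^{2n}\times\mathbb R\to\mathbb C^n$. By Efroymson's theorem, approximate the extension by a Nash map $\Psi'$, with error at most $\langle\xi\rangle^{-C}$ for a large $C$. A Nash map extends holomorphically, with polynomial bounds, to a neighbourhood of the real space whose width decreases at most polynomially. Therefore
$$\Phi_s(z,\xi)=\pi\big(\Psi'(\xi,s)+(1-s)(z-\Psi'(\xi,0))\big)$$
is holomorphic on $Z_R\times[0,1]$, with tame values and derivatives. It does not depend on $R$. We have $\Phi_0=\pi(z)$, and $\Phi_1$ takes its values in a fixed compact set.

**Isomorphisms on $X_R$.** By Theorem 1, the given homotopy class contains a holomorphic isomorphism $\phi:E\to F$. The isomorphism $\Phi_1^*\phi$ is moderate, since it involves $\phi$ only on a fixed compact set.

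Call a moderate isomorphism $f$ on $X_R$ *normal* if there is a moderate isomorphism $\Phi^*E\to\Phi^*F$ on $Z_R\times[0,1]$ which equals $f$ at $s=0$ and $\Phi_1^*\phi$ at $s=1$.

Lemma 3.14 identifies $\Phi^*E$ and $\Phi^*F$ with $E$ and $F$. It turns $\Phi_1^*\phi$ into an isomorphism $\phi_R:E\to F$ on $Z_R$, and $f$ is normal exactly when it is homotopic to $\phi_R$ on $Z_R$. By Proposition 3.15, applied $2n$ times, normal isomorphisms exist and form a single homotopy class on $X_R$.

The restriction of a normal isomorphism is normal. Comparison with $\Phi^*\phi$ shows that a normal isomorphism is topologically homotopic to $\phi$ on $X\cap Q_R$.

**Normalization of the determinants.** Put $R_k=2^{2^k}$. For $k\ge k_0$ choose normal isomorphisms $f_k$ on $X_{R_k}$, moderate with respect to $\nu=R_k$. By (3.5),
$$f_{k+1}^{-1}f_k=e^{\varphi_k}g_k\quad\text{on }X_{R_k},$$
where $e^{\varphi_k}$ and $g_k$ are the ends of sections of $\mathcal A_{GL_1}$ and $\mathcal A_E$. By Proposition 3.9 and (3.1), $\varphi_k$ extends from $X$ to a holomorphic function near $Q_{R_k}$ with $|\varphi_k|\le R_k^B$, for a constant $B$.

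Let $T_k$ be its Taylor polynomial at $0$, of a fixed degree $m\ge2B+1$. Near $Q_{R_k}$, Cauchy's estimates give
$$|T_j|\le R_k^C\quad(j\le k),\qquad|\varphi_j-T_j|\le CR_j^B(R_k/R_j)^{m+1}\le C/R_j\quad(j>k).$$
Hence the functions
$$\psi_k=\sum_{k_0\le j<k}T_j-\sum_{j\ge k}(\varphi_j-T_j)$$
are tame near $Q_{R_k}$ and satisfy $\psi_{k+1}-\psi_k=\varphi_k$.

Replace $f_k$ by $e^{\psi_k}f_k$. Now, for $k<l$, the map $f_l^{-1}f_k=g_{l-1}\cdots g_k$ is the end of a section of $\mathcal A_E$ on $X_{R_k}$, moderate with respect to $\nu=R_l$.

**Convergence.** Say that an automorphism over $X\cap Q_R$ has *complexity at most $L$* if it is the end of a holomorphic homotopy in $SL(E)$ which starts at $1$, is defined on $(X\cap Q_R^{1/L})\times[0,1]^{1/L}$, and is bounded by $e^L$.

Take as index set all the triples $(k,l,g)$, where $k_0\le k<l$ and $g$ is an automorphism over $X\cap Q_{R_k}$ of complexity at most $R_l$. Put $\nu=R_l$, and apply Proposition 3.13 to the homotopy ending at $f_l^{-1}f_kg$.

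We obtain a single constant $A$ with the following property. For all large $l$ and every such triple, there is an automorphism $g'$ over $X\cap Q_{R_l}$, of complexity at most $R_l^A$, with
$$\|(f_kg)^{-1}f_lg'-1\|\le e^{-R_l}\quad\text{on }X\cap Q_{R_k/2}.\tag{3.7}$$

Choose an integer $p\ge1$ with $2^p\ge A$. Then $R_l^A\le R_{l+p}$, so $(l,l+p,g')$ is again such a triple. Start with $g=1$ and a large $k_1$, and iterate along $k_{j+1}=k_j+p$. We obtain isomorphisms $F_j$ over $X\cap Q_{R_{k_j}}$, topologically homotopic to $\phi$, with
$$\|F_j^{\pm1}\|\le\exp R_{k_j}^C .$$

By (3.7), they converge locally uniformly to a holomorphic isomorphism $f:E\to F$, and $\|F_j^{-1}f-1\|\le1/2$ on $X\cap Q_{R_{k_j}/2}$. Since $R_{k_{j+1}}$ is a fixed power of $R_{k_j}$, both $f$ and $f^{-1}$ have finite order.

Finally, $\phi^{-1}f$ is homotopic to the identity over a compact set containing $\Psi_1(X)$. Pulling back by $\Psi$ shows that it is homotopic to the identity over $X$. This proves Theorem 2. $\square$

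## 4. A classification result for projective modules

We first justify example (c) of Section 1.

**Lemma 4.1.** *The image of an idempotent matrix $\Pi$ over $\mathcal O_{\rm fo}(X)$ is a bundle of finite order.*

*Proof.* Let $r$ be the rank, let $z_0\in X$, and put $\nu=\langle z_0\rangle$. Extend $\Pi$ by $\pi$ to a ball of radius $\delta=\nu^{-C}$ about $z_0$. The principal minors of order $r$ have sum $1$, so one of them, $d$, satisfies $|d(z_0)|\ge1/C$.

Apply Lemma 3.6 to the circle $\{z_0+tv:|t|=1\}$, with $v$ uniform in $\{\delta/4<|v|<\delta/2\}$. It gives $v$ such that $1/d$ is moderate near this circle. Use the coordinates $z=z_0+tv+x$, with $x\perp v$.

Let $B:\operatorname{Im}\Pi\to\mathbb C^r$ be the coordinate projection corresponding to $d$. It has a moderate inverse near the circle. The zeros of $\det B$ in the disc are among those of $d$, and their number is tame by (3.1). Lemma 3.4(a), with $P=\{0\}$, gives a moderate frame near $z_0$. Points in a bounded set are handled by compactness. $\square$

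**Theorem 3.** *For every $r$, the natural maps give bijections between the isomorphism classes of:*

*(i) finitely generated projective $\mathcal O_{\rm fo}(X)$-modules of rank $r$;*

*(ii) vector bundles of finite order and rank $r$ on $X$;*

*(iii) topological complex vector bundles of rank $r$ on $X$.*

*Proof.* The map from (i) to (ii) is defined by Lemma 4.1. It is injective, because an isomorphism of finite order between images of idempotents is given by a matrix over $\mathcal O_{\rm fo}(X)$, as is its inverse. The map from (ii) to (iii) is injective by Theorem 2.

For surjectivity, we first show that a moderate bundle $V$ on $K^+$ is moderately isomorphic to a pull-back from $K$. Take $\Theta$ from Lemma 3.14, and a fine cut with values $\xi_j$ as in Proposition 3.15. Glue the bundles $V|_{\xi=\xi_j}$ by the maps $\Theta(\xi_j,\xi_{j-1})$. This gives a moderate bundle $E$ on $K$.

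The isomorphisms $\Theta(\xi,\xi_j):E\to V$ on the slices differ on the walls by
$$\Theta(\xi,\xi_{j-1})^{-1}\,\Theta(\xi,\xi_j)\,\Theta(\xi_j,\xi_{j-1}).$$
This equals $1$ at $\xi=\xi_j$, so contracting $\xi$ to $\xi_j$ gives a homotopy to $1$. By Proposition 3.12, the isomorphisms can be corrected so that they glue.

Now give a topological bundle a holomorphic structure $E_0$, by Theorem 1, and a smooth metric. The bundle $\Phi_1^*E_0$ is moderate on $Z_R$, so it descends to a moderate bundle $E_R$ on $X_R$. By Proposition 3.15, $E_R$ and $E_{2R}$ are moderately isomorphic on $X_R$.

Glue these bundles for $R=2^k$, and use the norm of $E_{2^k}$ over $Q_{2^k}\setminus Q_{2^{k-1}}$. The result $E$ has finite order. It is topologically isomorphic to $E_0$ on compact sets, and hence on $X$, by pull-back under $\Psi_1$. So the map from (ii) to (iii) is onto.

Finally, let $E$ have finite order. Give a topological complement $E'$ a structure of finite order. By Theorem 2, $E\oplus E'$ has a trivialization of finite order. So $E$ is the image of an idempotent over $\mathcal O_{\rm fo}(X)$. $\square$

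The structures produced here are those of Definition 1.1. We do not claim that they carry metrics whose curvature has polynomial growth.

**Corollary 3.** *A unimodular row over $\mathcal O_{\rm fo}(X)$ can be completed to an invertible matrix over this ring if and only if it can be completed continuously. Every continuous map from $X$ to a complex Grassmannian is homotopic to a map $z\mapsto\operatorname{Im}\Pi(z)$, where $\Pi$ is an idempotent matrix over $\mathcal O_{\rm fo}(X)$.*

*Proof.* A row can be completed exactly when its kernel is free, so Theorem 3 gives the first assertion. A map to a Grassmannian gives a topological isomorphism $E\oplus E'\to X\times\mathbb C^N$. Give both summands structures of finite order and apply Theorem 2. $\square$

## References

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BR] B. Berndtsson, J.-P. Rosay, Quasi-isometric vector bundles and bounded factorization of holomorphic matrices, *Ann. Inst. Fourier* 53 (2003), 885–901.

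[Ca] H. Cartan, Idéaux et modules de fonctions analytiques de variables complexes, *Bull. Soc. Math. France* 78 (1950), 29–64.

[CG] M. Cornalba, P. Griffiths, Analytic cycles and vector bundles on non-compact algebraic varieties, *Invent. Math.* 28 (1975), 1–106.

[Gra] H. Grauert, Analytische Faserungen über holomorph-vollständigen Räumen, *Math. Ann.* 135 (1958), 263–273.

[Gri] P. Griffiths, Function theory of finite order on algebraic varieties, I(A), *J. Differential Geom.* 6 (1972), 285–306.

[Ho] G. Horrocks, Projective modules over an extension of a local ring, *Proc. London Math. Soc.* 14 (1964), 714–718.

[KV] M. Karoubi, O. Villamayor, K-théorie algébrique et K-théorie topologique I, *Math. Scand.* 28 (1971), 265–307.

[Lu] D. Luenberger, Canonical forms for linear multivariable systems, *IEEE Trans. Automat. Control* 12 (1967), 290–293.

[Ma] M. Maican, On vector bundles of finite order, arXiv:math/0507454.

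[Pa] N. Pali, Faisceaux $\bar\partial$-cohérents sur les variétés complexes, *Math. Ann.* 336 (2006), 571–615.

[Qu] D. Quillen, Projective modules over polynomial rings, *Invent. Math.* 36 (1976), 167–171.

[Sk] H. Skoda, Application des techniques $L^2$ à la théorie des idéaux d'une algèbre de fonctions holomorphes avec poids, *Ann. Sci. École Norm. Sup.* 5 (1972), 545–579.

[Su] A. Suslin, Projective modules over polynomial rings are free, *Dokl. Akad. Nauk SSSR* 229 (1976), 1063–1066.
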